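\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\vv}{\mathsf{v}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\lf}{in}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\val}{val}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Lattices in crystalline representations\\ up to a logarithmic loss of precision}
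\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a finite tamely ramified extension of $\Q_p$ and $V$ a crystalline
representation of $G_K$, of any dimension, whose Hodge--Tate weights lie in an
interval of length $h$. We introduce integral structures on the filtered
$\varphi$-module of $V$, the \emph{harmonic valuations}, by an explicit
semistability condition. We prove that they correspond to the Galois-stable
lattices of $V$ up to an error which is logarithmic in $h$. We deduce that two
crystalline lattices are congruent modulo $p^n$ if and only if their filtered
$\varphi$-modules are, with a loss of $O(\log h)$ digits in each direction. In
dimension two, this determines the radius of local constancy in $a_p$ up to a
logarithmic term.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $K$ be a finite tamely ramified extension of $\Q_p$, with ramification index
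$e$ and absolute Galois group $G_K$. Let $E$ be a finite extension of $\Q_p$
containing the conjugates of $K$, with valuation $v$ normalised by $v(p)=1$. We
consider crystalline $E$-linear representations $V$ of $G_K$, of dimension $d$,
such that the filtration of $\D=D_{\mathrm{cris}}(V)$ has its jumps in $[0,h]$,
where $h\geq1$ is an integer. Our goal is to locate the stable lattices
$T\subset V$ in terms of $\D$, and to decide which digits of $\D$ are seen by
$T/p^nT$.

Caruso and Lubicz \cite{CL1} developed linear algebra over $\Z_p[[u]]$, together
with an analysis of its precision, and used it in \cite{CL2} to compute a lattice
and its semisimplified reduction from $\D$. Any such computation starts from an
approximation of $\D$, so one wants to know how good it has to be. When $e=1$ and
$h\leq p-2$, Fontaine--Laffaille theory \cite{FL} answers this with no loss at
all. In large weight, the explicit comparisons that we know lose a number of
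digits which is at least linear in $h$. For Wach modules, Berger \cite{Ber04}
loses $\alpha(h)=\sum_{j\geq0}\lfloor h/(p^j(p-1))\rfloor$ digits. For the
two-dimensional representations $V_{k,a_p}$ of $G_{\Q_p}$, Berger \cite{Ber12}
and Torti \cite{Tor1} obtain a congruence modulo $p^n$ when
$$v(a_p-a_p')\geq 2v(a_p)+\alpha(k-1)+n.$$
In higher dimension, Liu \cite{Liu} attaches lattices in $\D$ to lattices in $V$,
compatibly with torsion quotients up to a constant depending on $h$, and Torti
\cite{Tor2} proves local constancy by means of analytic families.

We show that the loss is only logarithmic in $h$, provided that precision is
measured with the right integral structure on $\D$. Let us describe it for
$K=\Q_p$. A valuation $w$ on $\D$, for instance the one attached to a lattice, has
a reduction $\gr\D$. This reduction carries three filtrations, induced by
$w\circ\varphi^{-1}$, by $w\circ\varphi$ and by the Hodge filtration. Write
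$\deg_+$, $\deg_-$, $\deg_H$ for the corresponding degrees. We call $w$
\emph{harmonic} if
$$p\deg_+(U)+\deg_-(U)+(p-1)\deg_H(U)\leq0$$
for every subobject $U$ of $\gr\D$, with equality for $U=\gr\D$. The general
definition is in \S\ref{sec:harm}. A filtered $\varphi$-module is weakly
admissible if and only if it has a harmonic valuation (Corollary~\ref{cor:wa}).

All our losses are expressed with the number
$$\kappa=\log_p(e^2d^3h)+15,$$
which depends neither on $E$ nor on the slopes of $\varphi$. The first result
concerns the matrix of periods of $V$, whose entries lie in a ring equipped with
Gauss valuations (see Theorem~\ref{th:lattice} for the full statement).

\begin{theorem}\label{intro:lattice}
For every stable lattice of $V$ there is a harmonic valuation on $\D$, and for
every harmonic valuation on $\D$ there is a $G_K$-invariant valuation on $V$, with
respect to which the period matrix and its inverse have Gauss valuation at least
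$-(d-1)\kappa/2$.
\end{theorem}

Already for $d=2$, the term $\log_ph$ cannot be lowered (Example~\ref{ex:sharp}).

An \emph{$N$-perturbation} of $(\D,w)$ is obtained by multiplying $\varphi$, and
moving the filtration, by automorphisms $a$ with $w(a-1)>N$. Our main result is
the following (see Theorem~\ref{th:cong}). In it, $p^n$ denotes an element of $E$
of valuation $n>0$.

\begin{theorem}\label{intro:cong}
Let $T\subset V$ be a stable lattice, and let $w$ be attached to it by
Theorem~\ref{intro:lattice}.
\begin{enumerate}
\item Every $(n+(d-1)\kappa)$-perturbation of $(\D,w)$ comes from a crystalline
representation having a stable lattice $T'$ with $T'/p^nT'\simeq T/p^nT$.
\item Let $T'$ be a lattice in a crystalline representation $V'$ with jumps in
$[0,h]$. If $T'/p^nT'\simeq T/p^nT$ and $n\geq(2d-1)\kappa$, then
$D_{\mathrm{cris}}(V')$ is isomorphic to an $(n-(2d-1)\kappa)$-perturbation of
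$(\D,w)$.
\end{enumerate}
\end{theorem}

In \cite{CL1}, the precision of an input is described by a submodule rather than
by a number. Theorem~\ref{intro:cong} identifies, up to a logarithm, the precision
on $\D$ which is necessary and sufficient for $T/p^nT$. In dimension two it reads
as follows (see Corollary~\ref{cor:two}).

\begin{theorem}\label{intro:two}
Let $a_p,a_p'\in E$ have positive valuation. Put
$s=\min\big(v(a_p),\frac{k-1}{p+1}\big)$ and $\kappa=\log_p(8(k-1))+15$. If
$v(a_p-a_p')>s+n+\kappa$, then every stable lattice of $V_{k,a_p}$ is congruent
modulo $p^n$ to one of $V_{k,a_p'}$. Conversely, any such congruence with
$n\geq3\kappa$ forces $v(a_p-a_p')>s+n-3\kappa$.
\end{theorem}

The threshold $\frac{k-1}{p+1}$ is the one observed by Gouv\^ea \cite{Gou}. Much
is known about the residual representation near $a_p=0$. Berger, Li and Zhu
\cite{BLZ} showed that it is constant for $v(a_p)>\lfloor\frac{k-2}{p-1}\rfloor$,
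and Bergdall and Levin \cite{BL} for $v(a_p)>\lfloor\frac{k-1}{p}\rfloor$; see
\cite{Guz} for unramified $K$. Under further hypotheses, Gouv\^ea's threshold is
reached in \cite{Ars} up to a logarithm and in \cite{LTXZ} exactly. In that
special case we do not improve on these last two works. What is new in
Theorem~\ref{intro:two} is the radius around every $a_p$, modulo every $p^n$, and
its optimality. Corollary~\ref{cor:ind} is an analogue of \cite{BLZ} in every
dimension. We do not treat wildly ramified $K$ or non-crystalline representations,
and we have not optimised the constant $15$.

The proof rests on a maximum principle. If the period matrix is badly
conditioned, one of its exterior powers is close to a matrix of rank one. Ratios
of entries of that matrix are then almost Galois invariant. We show that an almost
invariant function is either close to a constant or has a very large slope, and
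periods have slopes $O(dh)$. This is the origin of the logarithm. The constants so
obtained define a quotient of $\gr\D$, to which the harmonic inequality applies.

Several ideas are borrowed. The treatment of almost invariant elements follows
Tate's method \cite{Tate}, and the logarithmic loss is akin to the bounds of Dwork
and Robba \cite{DR}. Corollary~\ref{cor:wa} is modelled on Laffaille's criterion
\cite{Laf}, which Cornut \cite{Cor} interprets as a fixed point theorem in a
building; the strongly divisible lattices of that criterion are in general not
harmonic. The link between semistability and minima of convex functions is
classical, see \cite{KLM}.

In \S\ref{sec:B} we study the ring of periods and its almost invariant elements.
Harmonic valuations are introduced in \S\ref{sec:val}. We prove
Theorem~\ref{intro:lattice} in \S\ref{sec:per}, and the results on congruences in
\S\ref{sec:prec}.

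\section{Arithmetic of the ring $B$}\label{sec:B}

In this section we recall what we need about the Gauss valuations of the ring of
Fargues and Fontaine, and we prove the estimate which produces the logarithm.

\subsection{Notations}

We view $E$ inside an algebraic closure of $K$, whose completion $C$ has residue
field $\bar k$. Let $K_0\subset K$ and $E_0\subset E$ be the maximal unramified
subfields, of degrees $f$ and $f'$. Let $\varpi$ and $\pi$ be uniformisers of $K$
and $E$, and $k_E$ the residue field of $E$. The tilt $(C^\flat,v^\flat)$ contains
the usual elements $\varpi^\flat$ and $\varepsilon=(1,\zeta_p,\ldots)$, with
$v^\flat(\varpi^\flat)=1/e$ and $v^\flat(\varepsilon-1)=p/(p-1)$.

Consider the subring of $W(C^\flat)\otimes_{\mathcal O_{E_0}}E$ formed by the sums
$\sum_{j\gg-\infty}[a_j]\pi^j$ with bounded $a_j$. For $x>0$ it carries the
multiplicative \emph{Gauss valuation}
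$$v_x\Big(\sum[a_j]\pi^j\Big)=\min_j\big(jv(\pi)+xv^\flat(a_j)\big).$$
We let $B$ be its completion for all the $v_x$; see \cite[Ch.~1--3]{FF}.

Let $\W$ be the group of pairs $\gamma=(g,r)\in G_K\times\Z$ such that
$g\varphi^r$ is trivial on $E_0$. It surjects onto $G_K$ and onto $f\Z$. It acts
$E$-linearly on $B$, and $v_x(\gamma b)=v_{p^rx}(b)$. It contains $(1,f')$ and the
group $G=G_{KE_0}$.

\subsection{Leading forms}\label{sec:lead}

Fix compatible rational powers of an element of $C^\flat$ of valuation $1$, and let
$u^r$ be the classes of their Teichm\"uller lifts. The graded ring of $(B,v_x)$ is
then
$$\g=\bar k[\pi^{\pm1},u^{\Q}],$$
where $\pi^ju^r$ has degree $jv(\pi)+rx$. We write $\lf_x(b)$ for the leading form
of $b\neq0$, and extend this notation to $\Frac B$. The elements of $\g$ which are
free of $u$ and fixed by $G$, or by $(1,f')$, form the ring
$\gr E=k_E[\pi^{\pm1}]$.

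On a compact interval, $b\in B$ is approximated by finite sums $\sum[a_j]\pi^j$.
This gives the following facts.
\begin{itemize}
\item The function $x\mapsto v_x(b)$ is concave and piecewise affine.
\item Its right (resp.\ left) derivative is the least (resp.\ greatest) exponent
of $u$ in $\lf_x(b)$. For $x'$ slightly larger (resp.\ smaller) than $x$,
$\lf_{x'}(b)$ is the corresponding term of $\lf_x(b)$.
\end{itemize}
By multiplicativity, the second fact holds for any $b\in\Frac B$ with
$\lf_x(b)\in\g$. Both facts extend to vectors. For $z\in\Frac B$ nonzero, we
define the \emph{slope} $s_x(z)$ as $x$ times the right derivative of $v_x(z)$.

Put $x_m=p^{-m}$ for $m\in\Z$, and call the intervals $[x_{m+1},x_m]$
\emph{edges}. Let $\Sigma_m$ be the set of the $e$ embeddings $\tau:K\to E$ which
induce $\varphi^m$ on $K_0$, and set
$$\xi_{m,\tau}=\tau(\varpi)-[\varpi^\flat]^{p^m}\qquad(\tau\in\Sigma_m).$$
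The zeros of $t=\log[\varepsilon]$ are simple, and they are those of the
$\xi_{m,\tau}$. In particular $t/\prod_\tau\xi_{m,\tau}$ lies in $B$ and has
affine valuation on $[x_{m+1},x_{m-1}]$. So the valuation of an element of
$B[1/t]$ is concave on each edge.

The form $\bar\xi_{m,\tau}=\lf_{x_m}(\xi_{m,\tau})$ has two terms, with exponents
$0$ and $p^m/e$. Since $K$ is tame, the elements $\tau(\varpi)$ for
$\tau\in\Sigma_m$ have distinct leading forms. Hence \emph{the
$\bar\xi_{m,\tau}$, for $\tau\in\Sigma_m$, are pairwise comaximal in $\g$}. This
is our only use of tameness. Finally we put $B_{m,\tau}=B[\xi_{m,\tau}/t]$. At
$x_m$, its elements have leading forms in
$\g_{m,\tau}=\g[\bar\xi_{m,\tau'}^{-1}:\tau'\neq\tau]$. By comaximality,
$\bigcap_\tau\g_{m,\tau}=\g$, and $\bar\xi_{m,\tau}$ is not a unit of
$\g_{m,\tau}$.

\subsection{Almost invariant elements}

\begin{proposition}\label{prop:inv}
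Let $x>0$ and $N>4$. Let $z\in\Frac B$ be nonzero, with
$v_x(gz-z)\geq v_x(z)+N$ for all $g\in G$. Then there is $c\in E$ with
$v(c)\geq v_x(z)$ such that
\begin{itemize}
\item either $v_x(z-c)>v_x(z)$,
\item or $v_x(z-c)=v_x(z)$ and $|s_x(z-c)|>p^{N-8}/e$.
\end{itemize}
\end{proposition}

\begin{proof}
If $s_x(z)\neq0$, take $c=0$. Otherwise, write $\lf_x(z)$ as a quotient of two
elements of $\g$. The quotient of their lowest terms is free of $u$ and fixed by
$G$, so it is the leading form of some $c\in E$. Then either $v_x(z-c)>v_x(z)$ or
$s_x(z-c)>0$. Replacing $z$ by $z-c$, we may thus assume $s_x(z)\neq0$.

Next, replace $z$ by the product of its images under representatives of
$G_{E_0}/G$. This multiplies the slope by $e$, and the hypothesis now holds for
all $g\in G_{E_0}$. It remains to prove that $|s_x(z)|>p^{N-8}$. Put
$\mu=v_x(z)+N$.

Choose $j\in\Z$ with $1/p\leq p^jx<1$, and put $q=[\varepsilon]^{p^j}$ and
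$r=p^{j+1}x/(p-1)$. Thus $\frac1{p-1}\leq r<\frac p{p-1}\leq2$. We have
$[\varepsilon]-1=\sum_i p^i[\beta_i]$ with $\beta_0=\varepsilon-1$ and
$v^\flat(\beta_i)\geq p^{-i}v^\flat(\beta_0)$, so the term $i=0$ strictly
dominates for $v_{x'}$ when $x'<1$. Hence, for $k\geq0$, the element
$q^{1/p^k}-1$ has valuation $r/p^k$, and its leading form is a monomial in $u$.
Consequently:
\begin{itemize}
\item on $E(q^{1/p^k})$, $v_x$ is the Gauss valuation in the variable
$q^{1/p^k}-1$;
\item the powers $(q^{1/p^k}-1)^i$, for $0\leq i<p^k$, are orthogonal over $E(q)$;
\item $v_x(q^b-1)=r+v(b)$ for every nonzero integer $b$.
\end{itemize}
Fix $\theta>0$ with $\theta+2r<4$, and let $\gamma_k\in G_{E_0}$ have cyclotomic
character $1+p^k$.

\smallskip
\emph{Step 1: descent to the cyclotomic tower.} Let $F$ be the completed
perfection of $k_E((\varepsilon-1))$. Its algebraic closure is dense in
$C^\flat$, and its absolute Galois group is that of $E_0(\mu_{p^\infty})$.
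Changing $z$ by an element of valuation at least $\mu$, we may assume that it is a
quotient of finite sums with coefficients in a finite Galois extension $F'/F$.

Choose $a\in F'$ of trace $1$. Taking $p$-th roots repeatedly, we arrange that
$xv^\flat(a)>-\min(\theta,v(\pi))$. With sums over $\mathrm{Gal}(F'/F)$, we then
have $v_x(\sum g[a]-1)\geq v(\pi)+xv^\flat(a)>0$. So the element
$\sum g([a]z)/\sum g[a]$ differs from $z$ by valuation more than $\mu-\theta$. It
is invariant, hence a quotient of elements of
$W(\mathcal O_F)\otimes_{\mathcal O_{E_0}}\mathcal O_E$. In this ring
$\mathcal O_E[q^{1/p^\infty}]$ is $(\pi,q-1)$-adically dense. We obtain
$z_1\in E(q^{1/p^l})$, for some $l\geq1$, with $v_x(z-z_1)\geq\mu-\theta$.

\smallskip
\emph{Step 2: descent to a bounded level.} Write $z_1=\sum_bq^by_b$, with
$b\in p^{-l}\Z\cap[0,1)$ and $y_b\in E(q)$. The $q^b$ are related to the
orthogonal basis $(q^{1/p^l}-1)^i$ by an invertible integer matrix. So the
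coefficients of any such sum have valuation at least that of the sum minus $r$.

Let $b$ have denominator exactly $p^k$, with $k\geq2$. The coefficient of $q^b$ in
$\gamma_kz_1-z_1$ is
$$(q^{p^kb}-1)\gamma_ky_b+(\gamma_ky_b-y_b).$$
The first term has valuation $v_x(y_b)+r$. The second has valuation at least
$v_x(y_b)+k$, because $\gamma_k$ multiplies $q-1$ by $1$ plus an element of
valuation $k$. As $k>r$, we get $v_x(y_b)\geq\mu-\theta-2r>\mu-4$. Dropping these
terms gives $z_2\in E(q^{1/p})$ with $v_x(z-z_2)>\mu-4$. Since $N>4$, the elements
$z$ and $z_2$ have the same leading form.

\smallskip
\emph{Step 3: differentiation.} View $z_2$ as a rational function of
$Y=q^{1/p}-1$. We have $\gamma_2Y=(1+\delta)Y$, where $v_x(\delta)=1+r-r/p$ lies
in $(1,2)$. By Taylor's formula,
$$\gamma_2z_2-z_2=\sum_{i\geq1}\delta^i\,Y^iz_2^{(i)}/i!.$$
The operators $Y^i\partial_Y^i/i!$ do not lower the Gauss valuation, so
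$v_x(Y^iz_2^{(i)}/i!)\geq v_x(Yz_2')-v(i)$. The term $i=1$ therefore strictly
dominates, and $v_x(Yz_2')>\mu-6$.

Expand $z_2$ as a Laurent series on a thin annulus where the valuation of $Y$ is
slightly larger than $r/p$. Let $i_0$ be the exponent of the dominant term. Then
$s_x(z)=i_0r/p$, so $i_0\neq0$. Moreover $v_x(Yz_2')\leq v_x(z)+v(i_0)$, so
$v(i_0)>N-6$. Thus $|i_0|>p^{N-6}$, and we conclude because $r/p>p^{-2}$.
\end{proof}

\section{Valuations on filtered $\varphi$-modules}\label{sec:val}

This section is linear algebra. After some reminders, we define harmonic
valuations and give their first properties.

\subsection{Valuations and singular valuations}

A \emph{valuation} on a finite-dimensional space $W$ over a valued field is a map
$w:W\to\R\cup\{\infty\}$ of the form $w(\sum a_je_j)=\min(v(a_j)+w(e_j))$ for some
basis $(e_j)$, with $w(e_j)\in\R$. Such a basis is called \emph{orthogonal}.
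Valuations pass to duals, exterior powers, spaces of linear maps and scalar
extensions. We write $\gr W$ for the graded module and $\bar\eta$ for the leading
form of $\eta$. Submodules and quotients of $\gr W$ are always graded; they are
free. We put $e_J=\bigwedge_{j\in J}e_j$.

The following facts are standard \cite{GI,Par}. Two valuations have a common
orthogonal basis. A basis is orthogonal if and only if its leading forms are a
basis of $\gr W$, if and only if $w(e_1\wedge\dots\wedge e_d)=\sum w(e_j)$. Over
$E$, the valuations on $W$ form the extended Bruhat--Tits building, a locally
compact polyhedral $\mathrm{CAT}(0)$ space. In a common orthogonal basis,
$\dist(w,w')^2=\sum(w(e_j)-w'(e_j))^2$, and the geodesic from $w$ to $w'$
interpolates linearly the valuations of the $e_j$. For $\eta\in\Lambda^iW$, the
function $w\mapsto w(\eta)$ is concave along geodesics. We also write
$|w-w'|=\sup_{\eta\neq0}|w(\eta)-w'(\eta)|$.

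Still over $E$, let $U\subset\gr W$ be a submodule. Choose an orthogonal basis,
part of which lifts a basis of $U$, and add $\theta$ to the valuations of that
part. This defines a valuation $w[U,\theta]$. Since $w$ takes discrete values,
$w[U,\theta]$ does not depend on the basis when $\theta>0$ is small. In
particular it is then preserved by every isometry of $w$ which stabilises $U$.

Now let $(D,w)$ and $(V,\omega)$ be valued $E$-spaces of dimension $d$. Let $P$ be
an isomorphism between their extensions to a valued field $H\supset E$. There are
orthogonal bases $(\eta_j)$ and $(y_j)$ over $H$ with $P\eta_j=y_j$. The numbers
$\sigma_j=\omega(y_j)-w(\eta_j)$, arranged increasingly, are the \emph{singular
valuations} of $P$. The valuation of $\Lambda^iP$ is
$\delta_i=\sigma_1+\dots+\sigma_i$. If $\sigma_i<\sigma_{i+1}$, its leading form
has rank one. It equals $\bar y\otimes\psi$, where
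$\bar y=\bar y_1\wedge\dots\wedge\bar y_i$ and
$\psi=\bar\eta_1^*\wedge\dots\wedge\bar\eta_i^*$.

\begin{lemma}\label{lem:move}
Assume that $\sigma_i<\sigma_{i+1}$ and that $\bar y$ is proportional to a
homogeneous element of $\Lambda^i\gr V$. This element spans $\Lambda^iU$ for a
submodule $U\subset\gr V$ of rank $i$. For small $\theta>0$, replacing $\omega$ by
$\omega[U,\theta]-i\theta/d$ leaves $\delta_d$ unchanged and strictly increases
$\delta_1,\dots,\delta_{d-1}$. The same holds for $\psi$ and the dual valuation on
$D^*$.
\end{lemma}

\begin{proof}
Let $U$ be the kernel of exterior multiplication by this element. Its formation
commutes with extension to $\gr H$, where it is spanned by
$\bar y_1,\dots,\bar y_i$. So passing to $\omega[U,\theta]$ raises the valuation
of $y_j$ by at least $\theta$ for $j\leq i$, and by at least $0$ for $j>i$. It
raises that of $y_1\wedge\dots\wedge y_d$ by exactly $i\theta$. Hence these are
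equalities and $(y_j)$ stays orthogonal. For small $\theta$ the order of the
$\sigma_j$ is unchanged, and $\delta_j$ increases by $\theta(\min(i,j)-ij/d)$. The
last assertion follows by transposition.
\end{proof}

\subsection{Balanced valuations}

Let $w$ be a valuation on an $E$-space $W$. A decreasing filtration of $W$ induces
one on $\gr W$. So does a second valuation $w'$: the step of index $\lambda\in\R$
is spanned by the $\bar\eta$ with $w'(\eta)-w(\eta)\geq\lambda$. A common
orthogonal basis splits this filtration, $\bar e_j$ having index
$w'(e_j)-w(e_j)$. Conversely, by the determinant criterion, a homogeneous basis of
$\gr W$ which splits it lifts to a common orthogonal basis.

The \emph{degree} of a submodule or quotient of $\gr W$ is the sum of the jumps of
the induced filtration. Let $Q$ be a quotient of rank $i$, and let $\psi$ generate
$\Lambda^iQ^*$. If $(\bar e_j)$ splits the filtration, with indices $\lambda_j$,
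then
\begin{equation}\label{eq:deg}
\deg Q=\max\Big\{\sum_{j\in J}\lambda_j\ :\ \psi(\bar e_J)\neq0\Big\}.
\end{equation}

Fix $e$ filtrations $F_\tau$ of $W$, with integer jumps in $[0,h]$, and two
valuations $w_+$, $w_-$. They define degrees $\deg_\tau$, $\deg_+$, $\deg_-$, and
we put
$$\Delta=p\deg_++\deg_-+\frac{p-1}e\sum_\tau\deg_\tau.$$

\begin{definition}
The valuation $w$ is \emph{balanced between $w_+$ and $w_-$} if $\Delta(\gr W)=0$
and $\Delta(U)\leq0$ for every submodule $U$. Equivalently, $\Delta(\gr W)=0$ and
$\Delta(Q)\geq0$ for every quotient $Q$.
\end{definition}

\begin{lemma}\label{lem:speed}
If $w$ is balanced between $w_+$ and $w_-$, then
$$p\sup(w_+-w)\leq\sup(w-w_-),\qquad p\sup(w-w_+)\leq\sup(w_--w)+(p-1)h.$$
In particular $|w-w_\pm|\leq h+2|w_+-w_-|$.
\end{lemma}

\begin{proof}
Apply the definition to a submodule of rank one on which $\deg_+$ is the largest
jump, and to a quotient of rank one on which it is the smallest. This gives the
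two inequalities. They imply
$p|w-w_+|\leq|w-w_+|+|w_+-w_-|+(p-1)h$, whence the last assertion.
\end{proof}

\begin{lemma}\label{lem:centre}
There is a valuation $\mathsf c(w_+,w_-)$, balanced between $w_+$ and $w_-$, which
depends continuously on $(w_+,w_-)$ and is compatible with isomorphisms of the
data.
\end{lemma}

\begin{proof}
Choose generators $\eta_{\tau,k}$ of the lines $\det F_\tau^k$. The function
$$w\mapsto\frac p2\dist(w,w_+)^2+\frac12\dist(w,w_-)^2
-\frac{p-1}e\sum_\tau\sum_{k=1}^hw(\eta_{\tau,k})$$
is continuous and strongly convex, and it depends on the generators only through
an additive constant. So it has a unique minimiser $w$, which has the last two
properties.

Let $Q=\gr W/U$. Two filtrations of $\gr W$ can always be split simultaneously. So
we may compute the variation of each term in a basis adapted to that term and to
$U$. We find that replacing $w$ by $w[U,\theta]-\theta$ changes the function by
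$\theta\Delta(Q)+O(\theta^2)$. Hence $\Delta(Q)\geq0$. For $U=0$ both signs of
$\theta$ are allowed, so $\Delta(\gr W)=0$.
\end{proof}

\subsection{Harmonic valuations}\label{sec:harm}

Let $\D$ be a filtered $\varphi$-module over $K$, free of rank $d$ over
$K_0\otimes E$, with jumps in $[0,h]$. We have $\D=\bigoplus_{m\in\Z/f}\D_m$,
where $K_0$ acts on $\D_m$ through $\varphi^m$. Frobenius maps $\D_m$ onto
$\D_{m-1}$. The filtration amounts to filtrations $\Fil_\tau$ of $\D_m$, for
$\tau\in\Sigma_m$. By a valuation on $\D$ we mean a valuation on each $\D_m$.

\begin{definition}
A valuation $w$ on $\D$ is \emph{harmonic} if, on each $\D_m$, it is balanced
between $w_+=w\circ\varphi^{-1}$ and $w_-=w\circ\varphi$.

For $N\geq0$, an \emph{$N$-perturbation} of $(\D,w)$ is a filtered
$\varphi$-module $(\D,a\varphi,(c_\tau\Fil_\tau)_\tau)$. Here
$a\in\prod_m\mathrm{GL}(\D_m)$ and $c_\tau\in\mathrm{GL}(\D_m)$, for
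$\tau\in\Sigma_m$, satisfy $w(a-1)>N$ and $w(c_\tau-1)>N$.
\end{definition}

It is convenient to move everything to $D=\D_0$. For $m\in\Z$ and
$\tau\in\Sigma_m$ we put
$$\Phi=\varphi^f,\qquad F_{m,\tau}=\varphi^m(\Fil_\tau),\qquad
w_m=w\circ\varphi^{-m}.$$
A valuation on $\D$ is then a family $(w_m)$ of valuations on $D$ with
$w_{m+f}=w_m\circ\Phi^{-1}$. It is harmonic when each $w_m$ is balanced between
$w_{m+1}$ and $w_{m-1}$, for the filtrations $F_{m,\tau}$.

\begin{lemma}\label{lem:harm}
Let $w$ be harmonic. Then $0\leq w_m-w_{m+1}\leq h$, and $\D$ is weakly
admissible. Moreover $w$ is harmonic for every $0$-perturbation of $(\D,w)$.
\end{lemma}

\begin{proof}
For the first assertion, apply Lemma~\ref{lem:speed} at an index $m$ which
maximises $\sup(w_{m+1}-w_m)$, and at one which maximises $\sup(w_m-w_{m+1})$.

Weak admissibility can be tested on $E$-stable subobjects
\cite[Prop.~3.1.1.5]{BM}, that is, on $\Phi$-stable subspaces $W\subset D$. Using a
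common orthogonal basis of $W$, we see that at $w_m$ we have
$\deg_\pm(\gr W)\geq(w_{m\pm1}-w_m)(\det W)$. Summed over a period, the right-hand
side gives $\mp v(\det\Phi|_W)$. So the sum of the inequalities
$\Delta(\gr W)\leq0$ gives
$$\frac1e\sum_{m\bmod f}\sum_\tau\deg(F_{m,\tau}|_W)\leq v(\det\Phi|_W),$$
with equality for $W=D$. This is weak admissibility.

Finally, $a$ and the $c_\tau$ are isometries which act trivially on $\gr\D$. So a
perturbation changes none of the filtrations of $\gr\D$.
\end{proof}

\section{Periods and lattices}\label{sec:per}

From now on $\D=D_{\mathrm{cris}}(V)$. We compare valuations on $\D$ and on $V$
through the singular valuations of the period map.

\subsection{The period map}

The crystalline comparison isomorphism is defined over $B[1/t]$, and it identifies
$V\otimes B_{\mathrm{dR}}^+$ with $\Fil^0$ \cite[Ch.~10]{FF}. Divisibility in $B$
can be read on divisors. So, after translating by powers of $\varphi$, we obtain an
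$E$-linear map $P:D\to V\otimes_EB$ with the following properties.
\begin{itemize}
\item[(P1)] For $\gamma=(g,r)\in\W$, acting diagonally on $V\otimes B$, we have
$\gamma(P\eta)=P(\varphi^r\eta)$.
\item[(P2)] The map $P$ is invertible over $B[1/t]$, and $t^hP^{-1}$ has entries
in $B$.
\item[(P3)] If $(e_j)$ splits $F_{m,\tau}$, with indices $\lambda_j$, then the
vectors $\xi_{m,\tau}^{-\lambda_j}Pe_j$ lie in $V\otimes B$ and form a basis of
$V\otimes B_{m,\tau}$.
\end{itemize}

Let $\omega$ be a $G_K$-invariant valuation on $V$. An example is the valuation
$\omega_T$ of a stable lattice $T$, for which the bases of $T$ are orthogonal and
of valuation $0$. We write $\omega_x$ for the extension of $\omega$ to
$(\Frac B,v_x)$. Given a valuation $w_m$ on $D$, let $\sigma_i(m)$ and
$\delta_i(m)$ be the numbers attached to $P$, $w_m$ and $\omega_{x_m}$.

By (P3) and \S\ref{sec:lead},
$(pv_{x_{m+1}}+v_{x_{m-1}}-(p+1)v_{x_m})(\det P)=-\frac{p-1}e\sum_\tau\deg
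F_{m,\tau}$. Hence, if $w_m$ is balanced between $w_{m+1}$ and $w_{m-1}$,
\begin{equation}\label{eq:det}
(p+1)\delta_d(m)=p\,\delta_d(m+1)+\delta_d(m-1).
\end{equation}

\subsection{A maximum principle}

The next proposition replaces (\ref{eq:det}) for the other $\delta_i$, when there
is a gap between singular valuations.

\begin{proposition}\label{prop:max}
Let $w_{m-1},w_m,w_{m+1}$ be any valuations on $D$, and let $S\geq1$ satisfy
$|w_m-w_{m\pm1}|\leq S$. Let $0<i<d$ and $A=\Lambda^iP$. Assume that
$$\delta_i(m)\leq\delta_i(m\pm1)\qquad\text{and}\qquad
\sigma_{i+1}(m)-\sigma_i(m)\geq8+\log_p(3edS).$$
\begin{enumerate}
\item The leading form of $A$ at $x_m$ is $\bar y\otimes\psi$, where
$\bar y\in\Lambda^i\gr V\otimes\g$ and $\psi$ generates $\Lambda^iQ^*$ for a
quotient $Q$ of $\gr D$ of rank $i$.
\item Suppose that $w_m$ is balanced between $w_{m+1}$ and $w_{m-1}$. Then
$\delta_i(m\pm1)=\delta_i(m)$, and $\bar y$ is a $\g$-multiple of a homogeneous
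vector $\bar y^{(m)}$ which is free of $u$. Moreover the image of the leading form
of $A$ at $x_{m+1}$ contains a nonzero homogeneous vector whose lowest term in $u$
is proportional to $\bar y^{(m)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Put $x=x_m$, $\delta=\delta_i(m)$ and $N=\sigma_{i+1}(m)-\sigma_i(m)$. Choose
orthogonal bases over $E$. Let $\ell$ be a coordinate form on $\Lambda^iV$ whose
row in $A$ attains the valuation $\delta$. For $\eta\in\Lambda^iD$ put
$b(\eta)=\ell(A\eta)\in B$. Then
$$v_x(b(\eta))\geq\delta+\omega(\ell)+w_m(\eta).$$
Call $\eta\neq0$ \emph{extremal} if equality holds, and fix an extremal basis
vector $e_I$.

We first bound slopes. If $\eta$ is extremal, the hypotheses give
$v_{x_{m\pm1}}(b(\eta))\geq v_x(b(\eta))-iS$. By concavity,
$$-\frac{iS}{p-1}\leq s_x(b(\eta))\leq\frac{piS}{p-1}.$$
Therefore $|s_x(b(\eta)/b(e_I))|\leq3dS$ for every extremal $\eta$.

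Let $e_J\neq e_I$ be an extremal basis vector, and put $z=b(e_J)/b(e_I)$. For
$g\in G$, (P1) gives $gb(\eta)=\ell_g(A\eta)$, where $\ell_g=\ell\circ g^{-1}$ has
the same valuation as $\ell$. Thus
$$gz-z=\frac{\ell_g(Ae_J)\,\ell(Ae_I)-\ell(Ae_J)\,\ell_g(Ae_I)}
{b(e_I)\cdot gb(e_I)}.$$
The numerator is a matrix coefficient of $\Lambda^2A$, and $\Lambda^2A$ has
valuation $2\delta+N$. Hence $v_x(gz-z)\geq v_x(z)+N$.

Let $c_J$ be given by Proposition~\ref{prop:inv}. In the second alternative,
$e_J-c_Je_I$ would be extremal with $|s_x(z-c_J)|>3dS$, which we have excluded. So
$\lf_x(z)\in\gr E$. The leading form of $A$ has rank one, and we have shown that
one of its nonzero rows is proportional to some $\psi\in\Lambda^i(\gr D)^*$ with
$\psi(\bar e_I)=1$. By Lemma~\ref{lem:move}, $\psi$ comes from a quotient $Q$. We
take $\bar y=\lf_x(Ae_I)$.

\smallskip
2. For every $\eta$ with $\psi(\bar\eta)\neq0$, we have
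$\omega_x(A\eta)=\delta+w_m(\eta)$ and $\lf_x(A\eta)=\psi(\bar\eta)\bar y$. Let
$r_{\min}$ and $r_{\max}$ be the extreme exponents of $u$ in $\bar y$. We apply
this to three kinds of vectors $\eta$, each provided by (\ref{eq:deg}).

First take an orthogonal basis which splits $F_{m,\tau}$. By (P3), $\bar y$ is
divisible by $\bar\xi_{m,\tau}^{\,\deg_\tau Q}$. These factors are comaximal, so
their product divides $\bar y$, and
\begin{equation}\label{eq:width}
x(r_{\max}-r_{\min})\geq\frac1e\sum_\tau\deg_\tau Q.
\end{equation}
Next take $\eta_\pm$ with $\psi(\bar\eta_\pm)\neq0$ and
$w_{m\pm1}(\eta_\pm)-w_m(\eta_\pm)=\deg_\pm Q$. The valuation of $A\eta_\pm$ is
concave, with left and right derivatives $r_{\max}$ and $r_{\min}$ at $x$. Since
$\delta_i(m\pm1)\leq\omega_{x_{m\pm1}}(A\eta_\pm)-w_{m\pm1}(\eta_\pm)$, we get
\begin{align}
\delta_i(m+1)-\delta&\leq-(1-\tfrac1p)\,x\,r_{\max}-\deg_+Q,\label{eq:plus}\\
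\delta_i(m-1)-\delta&\leq(p-1)\,x\,r_{\min}-\deg_-Q.\label{eq:minus}
\end{align}
Combining the three inequalities,
$$0\leq p\big(\delta_i(m+1)-\delta\big)+\big(\delta_i(m-1)-\delta\big)
\leq-\Delta(Q)\leq0.$$
So $\delta_i(m\pm1)=\delta$, and (\ref{eq:width}), (\ref{eq:plus}),
(\ref{eq:minus}) are equalities.

Equality in (\ref{eq:width}) says that
$\bar y/\prod_\tau\bar\xi_{m,\tau}^{\,\deg_\tau Q}$ involves a single power of
$u$. This gives $\bar y^{(m)}$. Equality in (\ref{eq:plus}) says that $\eta_+$
attains $\delta_i(m+1)$, and that the valuation of $A\eta_+$ is affine on
$[x_{m+1},x_m]$. The leading form of $A\eta_+$ is then constant on the interior of
this edge. It is both the highest term of $\psi(\bar\eta_+)\bar y$ and the lowest
term of $\lf_{x_{m+1}}(A\eta_+)$, which proves the last assertion.
\end{proof}

\subsection{From lattices to harmonic valuations and back}

Let $w$ be a valuation on $\D$. By (P1), $\delta_i(m)$ has period $f$ in $m$. We
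call $(\omega,w)$ \emph{normalised} if $\delta_d(m)=0$ for all $m$. Its
\emph{defect} is then the least $R\geq0$ such that
\begin{equation}\label{eq:defect}
\delta_i(m)\geq-\tfrac R2\,i(d-i)\qquad\text{for all }m\text{ and }0\leq i\leq d.
\end{equation}
The cases $i=1$ and $i=d-1$ say that $P$ and $P^{-1}$ have valuation at least
$-(d-1)R/2$ at each $x_m$. We say that the defect is \emph{attained} at $(m,i)$ if
$0<i<d$ and (\ref{eq:defect}) is an equality. In that case
\begin{equation}\label{eq:gap}
\sigma_{i+1}(m)-\sigma_i(m)=\delta_{i+1}(m)+\delta_{i-1}(m)-2\delta_i(m)\geq R.
\end{equation}

For $d=1$ the defect is $0$. For $d\geq2$, the constant $\kappa$ satisfies
\begin{equation}\label{eq:kappa}
R>8+\log_p\big(3ed(5h+4dR)\big)\qquad\text{for all }R\geq\kappa.
\end{equation}
Indeed $\kappa\leq2e+2d+h+12\leq10edh$, so
$3ed(5h+4d\kappa)<128e^2d^3h\leq p^{\kappa-8}$. Moreover $p^R/(5h+4dR)$ increases
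for $R\geq2$.

\begin{theorem}\label{th:lattice}
Say that $\omega$ and $w$ are \emph{matched} if $(\omega,w)$ is normalised and has
defect at most $\kappa$.
\begin{enumerate}
\item Every $G_K$-invariant valuation $\omega$ on $V$ is matched with a harmonic
valuation on $\D$.
\item Every harmonic valuation $w$ on $\D$ is matched with a $G_K$-invariant
valuation on $V$.
\end{enumerate}
\end{theorem}

\begin{proof}
1. Let $\Cc_R$ be the set of valuations $w$ on $\D$ such that $(\omega,w)$ is
normalised, with defect at most $R$. It is nonempty for large $R$, since we may add
a constant to each $w_m$. Two of its elements satisfy $|w_m-w'_m|\leq(d-1)R$. The
$\delta_i(m)$ are concave and piecewise affine in $w$, and $\delta_d(m)$ is
affine. So $\Cc_R$ is a compact convex polyhedron.

Using Lemma~\ref{lem:centre}, define a continuous map $\Psi$ by
$\Psi(w)_m=\mathsf c(w_{m+1},w_{m-1})$. Its fixed points are harmonic.

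\smallskip
\emph{Claim. Suppose that $\Cc_R$ contains some $w^0$ with
$|w^0_m-w^0_{m+1}|\leq L$ for all $m$, and put $S=h+4L+4dR$. If
$8+\log_p(3edS)\leq R'\leq R$ and $\Cc_{R'}\neq\emptyset$, then $\Psi$ has a fixed
point in $\Cc_{R'}$.}

\smallskip
Let $w\in\Cc_{R'}$, and consider the triple $w_{m-1},\Psi(w)_m,w_{m+1}$. Comparing
with $w^0$ gives $|w_{m+1}-w_{m-1}|\leq2L+2dR$. So $|\Psi(w)_m-w_{m\pm1}|\leq S$ by
Lemma~\ref{lem:speed}. By (\ref{eq:det}), $\Psi(w)$ is normalised.

Suppose that its defect exceeds $R'$ and is attained at $(m,i)$. For the above
triple we then have $\delta_i(m)<\delta_i(m\pm1)$. In view of (\ref{eq:gap}), this
contradicts Proposition~\ref{prop:max}(2). So $\Psi$ preserves $\Cc_{R'}$. This is
a compact contractible polyhedron, and the Lefschetz fixed point theorem proves the
claim.

Fix any normalised $w^0$ and take $R=R'$ large. The claim shows that $\Psi$ has a
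normalised fixed point. By compactness there is one, $w$, whose defect $R$ is
minimal. Suppose that $R>\kappa$.

For each $m$ modulo $f$ at which the defect is attained, choose one corresponding
$i$. By Lemma~\ref{lem:harm}, (\ref{eq:gap}) and (\ref{eq:kappa}),
Proposition~\ref{prop:max}(1) applies with $S=h$. So Lemma~\ref{lem:move} lets us
modify $w_m$ so that $\delta_1(m),\dots,\delta_{d-1}(m)$ strictly increase. Hence
$\Cc_{R'}\neq\emptyset$ for some $R'<R$, which we may take as close to $R$ as we
wish. By (\ref{eq:kappa}), the claim applies with $w^0=w$ and $L=h$. It gives a
fixed point of defect less than $R$, a contradiction.

\smallskip
2. For any invariant $\omega$, the periodic sequence $\delta_d(m)$ satisfies
(\ref{eq:det}), so it is constant. Adding a constant to some $\omega_T$ therefore
gives a normalised pair. The invariant $\omega$ which are normalised and have
defect at most a given bound form a compact set. Choose one whose defect $R$ is
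minimal, and suppose that $R>\kappa$.

Let the defect be attained at $(m,i)$. By Proposition~\ref{prop:max}(2) it is also
attained at $(m\pm1,i)$, hence at $(m,i)$ for every $m\in\Z$. The last assertion
of that proposition now shows that all the vectors
$\bar y^{(m)}\in\Lambda^i\gr V\otimes_{k_E}\bar k$ span the same line.

By (P1), an element $(g,r)\in\W$ sends the line of $\bar y^{(m)}$ to that of
$\bar y^{(m+r)}$. So the common line is stable under $\W$. Stability under
$(1,f')$ shows that it is defined over $\gr E$. The submodule $U\subset\gr V$ which
it determines is stable under $G_K$, since $\W$ surjects onto $G_K$. For small
$\theta$, the valuation $\omega[U,\theta]-i\theta/d$ is therefore invariant. By
Lemma~\ref{lem:move}, applied at each $m$ modulo $f$, it is normalised and has
defect less than $R$. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:wa}
A filtered $\varphi$-module with jumps in $[0,h]$ is weakly admissible if and only
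if it has a harmonic valuation.
\end{corollary}

\begin{proof}
By the theorem of Colmez and Fontaine \cite{CF}, a weakly admissible module is of
the form $D_{\mathrm{cris}}(V)$, and Theorem~\ref{th:lattice} applies. The converse
is in Lemma~\ref{lem:harm}.
\end{proof}

\begin{example}\label{ex:sharp}\rm
Let $K=\Q_p$ and $h=(p-1)p^{j-1}$, and let $\chi$ be the cyclotomic character. Let
$V=E\vv_1\oplus E\vv_2$ be the sum of the characters $1$ and $\chi^{-h}$. The
lattice $T$ with basis $\vv_1+\vv_2$, $p^j\vv_2$ is stable. In a suitable basis of
$D$ we have $Pe_1=\vv_1$ and $Pe_2=t^h\vv_2$. Take $\omega=\omega_T$ and
$x=x_0=1$. Since $\lf_1(t^h)\notin\gr E$,
$$w'(a_1e_1+a_2e_2):=\omega_1\big(P(a_1e_1+a_2e_2)\big)
=\min\big(v(a_1),v(a_2)+v_1(t^h)\big)-j.$$
Let $(\omega,w)$ be normalised, of defect $R$. Then $w'\geq w_0-R/2$, whereas
$w_0(e_1\wedge e_2)=v_1(t^h)-j=w'(e_1\wedge e_2)+j$. So $R\geq j>\log_ph$, whether
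or not $w$ is harmonic.
\end{example}

\section{Congruences and precision}\label{sec:prec}

We now use the bounds on $P$ and $P^{-1}$ to transfer congruences from $\D$ to $V$
and back. We then make the result explicit in two cases.

\subsection{The congruence theorem}

\begin{theorem}\label{th:cong}
Let $w$ be harmonic and matched with $\omega$. Let $T=\{\omega\geq0\}$, and let
$n>0$ belong to $v(E^\times)$.
\begin{enumerate}
\item Let $\D'$ be an $(n+(d-1)\kappa)$-perturbation of $(\D,w)$. Then
$\D'=D_{\mathrm{cris}}(V')$ for a crystalline $V'$, which has a stable lattice $T'$
with $T'/p^nT'\simeq T/p^nT$.
\item Assume that $\omega=\omega_T$ and $n\geq(2d-1)\kappa$. Let $V'$ be
crystalline with jumps in $[0,h]$, and suppose that it has a stable lattice $T'$
with $T'/p^nT'\simeq T/p^nT$. Then $D_{\mathrm{cris}}(V')$ is isomorphic to an
$(n-(2d-1)\kappa)$-perturbation of $(\D,w)$.
\end{enumerate}
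\end{theorem}

In both proofs, a prime marks the objects attached to $\D'$ or $V'$.

\begin{proof}[Proof of 1]
The representation $V'$ exists by Lemma~\ref{lem:harm} and \cite{CF}. Define
isomorphisms $D\to D'$ by
$$M_m=\varphi'^m\varphi^{-m},\qquad M_{m,\tau}=\varphi'^mc_\tau\varphi^{-m}.$$
Then $M_{m,\tau}$ maps $F_{m,\tau}$ onto $F'_{m,\tau}$. Also
$M_{m+1}=\varphi'^ma\varphi^{-m}$. So $M_{m+1}^{-1}M_m-1$ and
$M_{m,\tau}^{-1}M_m-1$ have $w_m$-valuation greater than $n+(d-1)\kappa$.

For nonzero $\vv'\in V'$, put
$$y_m=PM_m^{-1}P'^{-1}\vv',\qquad y_{m,\tau}=PM_{m,\tau}^{-1}P'^{-1}\vv'.$$
These vectors lie in $V\otimes B[1/t]$, and $y_{m,\tau}\in V\otimes B_{m,\tau}$ by
(P3). Since $\omega$ and $w$ are matched,
\begin{equation}\label{eq:jump}
\omega_{x_m}(y_{m+1}-y_m),\ \omega_{x_m}(y_{m,\tau}-y_m)\ \geq\
\omega_{x_m}(y_m)+n.
\end{equation}
Put $y(x)=y_m$ for $x_m\leq x<x_{m-1}$. By (P1), an element $(g,r)\in\W$ sends the
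vector $y_m$ attached to $\vv'$ to the vector $y_{m+r}$ attached to $g\vv'$.

Let $\vv\in V$ and $\mu\in\R\cup\{\infty\}$. Suppose that, at each $x_m$, the
vectors $y_m-\vv$, $y_{m+1}-\vv$ and $y_{m,\tau}-\vv$ either all have the same
leading form or all have valuation at least $\mu$. We claim that the function
$$x\mapsto\min\big(\mu,\ \omega_x(y(x)-\vv)\big)$$
is constant and that, if its value is less than $\mu$, then $\lf_x(y(x)-\vv)$ is an
element of $\gr V$ independent of $x$.

This function is continuous, and concave on each edge. At a point $x_m$ where it
equals $\mu$, it has a maximum. At any other $x_m$, the common leading form has
coordinates in $\bigcap_\tau\g_{m,\tau}=\g$. The left and right derivatives are
then its greatest and least exponents. So the function is concave on $(0,\infty)$.
It is invariant under $x\mapsto p^{f'}x$, hence constant. If its value is less than
$\mu$, all exponents of $u$ in the leading form vanish. This form is then
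independent of $x$ and fixed by $(1,f')$, which proves the claim.

By (\ref{eq:jump}), the claim applies to $\vv=0$ and $\mu=\infty$. So
$\omega'(\vv')=\omega_x(y(x))$ does not depend on $x$. It defines a
$G_K$-invariant ultrametric norm on $V'$, and $T'=\{\omega'\geq0\}$ is a stable
lattice.

Again by (\ref{eq:jump}), the claim applies to $\mu=\omega'(\vv')+n$ and any $\vv$.
As long as the constant is less than $\mu$, we raise it by adding to $\vv$ a lift
of the leading form. The values of $\omega$ are discrete, so this process stops. We
obtain $\vv\in V$ with
$$\omega_x(y(x)-\vv)\geq\omega'(\vv')+n\quad\text{for all }x.$$
In particular $\omega(\vv)=\omega'(\vv')$. The rule $\vv'\mapsto\vv$ gives a
well-defined map $T'\to T/p^nT$, which is $\mathcal O_E$-linear and
$G_K$-equivariant, with kernel $p^nT'$. It is onto by counting.
\end{proof}

\begin{proof}[Proof of 2]
Choose a harmonic $w'$ matched with $\omega_{T'}$. Lift the given isomorphism to an
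$\mathcal O_E$-linear isomorphism $\iota:T\to T'$, and put $Z=P'^{-1}\iota P$. We
shall approximate $Z$ by constant matrices.

Define valuations $w_{(x)}$ on $D$ by $w_{(x_m)}=w_m$ and geodesic interpolation,
affine in $x$, on each edge. Define $w'_{(x)}$ likewise. Let $\val_x$ be the
resulting valuation of linear maps over $(\Frac B,v_x)$. By concavity, the bounds
on $P^{\pm1}$ and $P'^{\pm1}$ extend from the points $x_m$ to the edges. So
$\val_x(Z^{\pm1})\geq-(d-1)\kappa$ for all $x$.

For $\gamma=(g,r)\in\W$, the operation $X\mapsto\varphi'^r\gamma(X)\varphi^{-r}$
carries $\val_{p^rx}$ to $\val_x$. By (P1),
\begin{equation}\label{eq:almost}
\val_x\big(\varphi'^r\gamma(Z)\varphi^{-r}-Z\big)
=\val_x\big(P'^{-1}(g\iota g^{-1}-\iota)P\big)\geq n-(d-1)\kappa.
\end{equation}
Say that $M\in\Hom_E(D,D')$ \emph{approximates $Z$ at $x$} if
$\val_x(Z-M)>n-d\kappa$. As $n-d\kappa\geq(d-1)\kappa$, such an $M$ is invertible.
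Any two of them satisfy
\begin{equation}\label{eq:two}
\val_x(M^{-1}\tilde M-1)>n-(2d-1)\kappa.
\end{equation}

\emph{Step 1: $Z$ can be approximated at every $x$.} Let
$\mu(x)=\sup_M\val_x(Z-M)$. This function is lower semicontinuous and invariant
under $x\mapsto p^{f'}x$. So it attains its minimum at some $x$. Suppose that
$\mu(x)\leq n-d\kappa$.

In orthogonal bases at $x$, choose each entry of $M$ to be a best approximation in
$E$ of the corresponding entry of $Z$. Let $z=\ell((Z-M)\eta)$ be an entry which
attains $\mu(x)$. By (\ref{eq:almost}), Proposition~\ref{prop:inv} applies to $z$
with $N=\kappa$. Its first alternative is excluded by the choice of $M$. After
changing that entry of $M$, we thus have $|s_x(z)|>p^{\kappa-8}/e>5h$.

Measure derivatives with respect to $\log x$. By Lemma~\ref{lem:harm}, the
one-sided derivatives of $w_{(x)}(\eta)+w'_{(x)}(\ell)$ have absolute value at most
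$4h$. If $s_x(z)<-5h$, take $x'$ slightly larger than $x$. If $s_x(z)>5h$, take
$x'$ slightly smaller. In this second case the left derivative of $v_x(z)$ exceeds
$4h$, because $t^hz\in B$ and the derivative of $v_x(t)$ drops by at most $1$ at
$x$. In both cases
$$v_{x'}(z)-w_{(x')}(\eta)-w'_{(x')}(\ell)<\mu(x).$$
Moreover $\lf_{x'}(z)$ is a monomial with nonzero exponent, so
$v_{x'}(z-c)\leq v_{x'}(z)$ for all $c\in E$. Hence $\mu(x')<\mu(x)$, a
contradiction.

\smallskip
\emph{Step 2: one approximation serves on a whole edge.} Use bases which are
orthogonal all along the edge. For an entry $z$ of $Z$, Step~1 provides constants
$c_x$ with $v_x(z-c_x)>\vartheta(x)$, where the threshold $\vartheta$ is affine in
$x$. Let $c$ be the constant attached to an end point where $\vartheta$ is largest.

Move away from this end point, and suppose that $v_x(z-c)>\vartheta(x)$ first fails
at $x_*$. Then $v(c-c_{x_*})\leq\vartheta(x_*)$. But both constants work at points
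$x$ just before $x_*$, so $v(c-c_{x_*})>\vartheta(x)\geq\vartheta(x_*)$. This is
absurd.

So there is $M_m$ which approximates $Z$ on all of $[x_m,x_{m-1}]$. By
(\ref{eq:almost}), we may choose these for $1\leq m\leq f$ and define the others by
$M_{m+f}=\Phi'M_m\Phi^{-1}$.

\smallskip
\emph{Step 3: the filtrations.} Use orthogonal bases for $w_m$ and $w'_m$ which
split $F_{m,\tau}$ and $F'_{m,\tau}$, with indices $\lambda_j$ and $\lambda'_i$. By
(P3), $Z_{ij}\in\xi_{m,\tau}^{\lambda_j-\lambda'_i}B_{m,\tau}$. If
$\lambda_j>\lambda'_i$, the entry $Z_{ij}$ therefore cannot have the same leading
form at $x_m$ as a nonzero constant. So
$v((M_m)_{ij})\geq v_{x_m}(Z_{ij}-(M_m)_{ij})$.

Replacing these entries of $M_m$ by $0$ gives a map $M_{m,\tau}$ which still
approximates $Z$ at $x_m$. It sends each step of $F_{m,\tau}$ into the same step of
$F'_{m,\tau}$, and it is invertible. Exchanging $V$ and $V'$ shows that
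corresponding steps have equal dimensions. So $M_{m,\tau}F_{m,\tau}=F'_{m,\tau}$.

Finally, identify $\D_m$ with $\D'_m$ by $\varphi'^{-m}M_m\varphi^m$, which depends
only on $m$ modulo $f$. Then $\varphi'$ becomes $a\varphi$ and $\Fil'_\tau$ becomes
$c_\tau\Fil_\tau$, where on $\D_m$
$$a=\varphi^{-m}M_m^{-1}M_{m+1}\varphi^m,\qquad
c_\tau=\varphi^{-m}M_m^{-1}M_{m,\tau}\varphi^m.$$
We conclude by (\ref{eq:two}), applied at $x_m$.
\end{proof}

\subsection{Applications}

The first consequence does not mention harmonic valuations.

\begin{corollary}
Let $V$ and $V'$ be crystalline with jumps in $[0,h]$. Suppose that they have
lattices which are congruent modulo $p^n$, with $n\geq(2d-1)\kappa$. Then they have
the same labelled Hodge--Tate weights, and the coefficients of the characteristic
polynomials of $\Phi$ and $\Phi'$ differ by elements of valuation greater than
$n-(2d-1)\kappa$.
\end{corollary}

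\begin{proof}
By Theorem~\ref{th:cong} we may take $\Phi'=(a\varphi)^f$, and $w(\varphi)\geq0$ by
Lemma~\ref{lem:harm}.
\end{proof}

For the rest of the paper $K=\Q_p$. Let $k\geq2$, $h=k-1$ and $v(a_p)>0$. Let
$V_{k,a_p}$ be the representation whose module $\D$ has a basis $e_1,e_2$, of Hodge
indices $h$ and $0$, with
$$\varphi e_1=p^he_2,\qquad\varphi e_2=-e_1+a_pe_2.$$
Many authors use its dual, which makes no difference for congruences.

\begin{corollary}\label{cor:two}
Theorem~\ref{intro:two} holds.
\end{corollary}

\begin{proof}
Let $T$ be a stable lattice, and $w$ a harmonic valuation matched with $\omega_T$.
Let $s'\leq h-s'$ be the singular valuations of $\varphi$ for $w$. Taking the trace
gives $s'\leq v(a_p)$.

After weighting as in $\Delta$, the gaps between the jumps of the three filtrations
are $p(h-2s')$, $h-2s'$ and $(p-1)h$. Let $L_+$, $L_-$, $L_H$ be their top lines.
Harmonicity says that no line carries more than half of the sum of the gaps. For
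$L_H$ this gives $s'\leq h/(p+1)<h/2$. So the leading form of $\varphi$ has rank
one, with image $L_+$ and kernel $L_-$.

If $s'<v(a_p)$, this form has trace zero and $L_+=L_-$. The condition for this line
then gives $s'\geq h/(p+1)$. Hence $w(\varphi)=s'=s$ in all cases. The converse part
of the theorem follows from Theorem~\ref{th:cong}(2), since
$a_p'-a_p=\mathrm{tr}((a-1)\varphi)$.

As $s>0$, the condition on lines also shows that $L_H$ differs from $L_+$ and
$L_-$. So $w(e_1\wedge\varphi e_1)=2w(e_1)+s$, that is,
$2w(e_1)-w(e_1\wedge e_2)=h-s$. This number is the valuation of the endomorphism
$\nu$ given by $e_2\mapsto e_1\mapsto0$. Put $a=1+(a_p'-a_p)p^{-h}\nu$, so that
$w(a-1)=v(a_p'-a_p)-s$. The Frobenius of $V_{k,a_p'}$ is $\varphi a$. It is
conjugate to $a\varphi$ by $a$, which preserves the filtration. We conclude by
Theorem~\ref{th:cong}(1).
\end{proof}

Finally, let $\lambda_1,\dots,\lambda_d\in[0,h]$ be integers, and let $\rho$ be a
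permutation of $\{1,\dots,d\}$. Let $\D$ have a basis $(e_j)$, of Hodge indices
$\lambda_j$, with $\varphi e_j=p^{\lambda_j}e_{\rho(j)}$. The corresponding $V$ is a
direct sum of representations induced from crystalline characters of unramified
extensions, so its reduction is known. Put
$$c_j=\sum_{l\geq0}p^{-l}\lambda_{\rho^l(j)}.$$

\begin{corollary}\label{cor:ind}
Let $a\in M_d(E)$ satisfy $v((a-1)_{ij})>c_j-c_i+n+(d-1)\kappa$ for all $i,j$. Then
$(\D,a\varphi,\Fil)$ comes from a crystalline representation which has a stable
lattice congruent modulo $p^n$ to a stable lattice of $V$.
\end{corollary}

\begin{proof}
Let $w$ be the valuation for which $(e_j)$ is orthogonal and $w(e_j)=c_j$. The
basis $(\bar e_j)$ splits the three filtrations. Using
$c_{\rho(j)}=p(c_j-\lambda_j)$, we find that $\Delta$ takes on the line of
$\bar e_j$ the value
$$(1-p)c_j+(p-1)(c_j-\lambda_j)+(p-1)\lambda_j=0.$$
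By (\ref{eq:deg}), $\Delta(Q)\geq0$ for every quotient $Q$, so $w$ is harmonic.
Apply Theorems~\ref{th:lattice}(2) and~\ref{th:cong}(1).
\end{proof}

\end{document}
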